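\documentclass[a4paper]{article}

\usepackage[utf8]{inputenc}
\usepackage[width=15cm,height=22cm]{geometry}
\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{enumitem}
\usepackage[hidelinks]{hyperref}

\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{definition}[proposition]{Definition}
\newtheorem{corollary}[proposition]{Corollary}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\jo}{\langle\omega\rangle}
\DeclareMathOperator{\dv}{div}
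\DeclareMathOperator{\curl}{curl}
\DeclareMathOperator{\re}{Re}

\begin{document}

\begin{center}
\uppercase{\textbf{Steady streaming as a fractional quadratic obstruction to the local controllability of the Navier--Stokes equations}}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We prove fractional quadratic obstructions to local null controllability for the incompressible Navier--Stokes equations, in dimensions two and three, with no-slip walls and one scalar control. They apply to a fluid pushed by a pressure gradient through a periodic array of obstacles or a corrugated channel, and to a fluid in a rotating non-circular planar container, whenever the geometry has a mirror symmetry. None of these systems is small-time locally null-controllable, even if the controls range over an arbitrarily large ball. The drift is quantified by the $H^{-3/2}$ norm of the control, and its direction is given by Rayleigh's law of steady streaming. For a general smooth source profile, we identify three successive drifts, of orders $H^{-1}$, $H^{-5/4}$ and $H^{-3/2}$.

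We also show that, under a M\"untz condition which never holds in dimension one, these obstructions persist in every finite time, without any sign condition on the quadratic kernel. For the three systems above, this condition holds for generic symmetric shapes. All results are valid for Leray solutions.
\end{abstract}

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Accessible version of the main results}

This article is concerned with the Navier--Stokes equations driven by a scalar control,
\begin{equation}\label{eq:NS}
\left\{
\begin{array}{ll}
\partial_t y-\Delta y+y\cdot\nabla y+\nabla p=u(t)f(x),\quad \dv y=0 & \quad\text{in }(0,T)\times\Omega,\\
y=0 & \quad\text{on }(0,T)\times\Gamma,\\
y(0)=y_0 & \quad\text{in }\Omega.
\end{array}
\right.
\end{equation}
Here $d\in\{2,3\}$, $\T=\R/\mathbb{Z}$, and $\Omega$ is a bounded connected open subset of $\T^n\times\R^{d-n}$, $0\le n\le d$, with nonempty smooth boundary $\Gamma$. The force $f\in C^\infty(\overline\Omega;\R^d)$ is fixed and $u\in L^2(0,T)$ is the control. We ask whether every small $y_0$ can be brought to rest.

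Marbach \cite{Marbach} studied the Burgers equation $y_t-y_{xx}+yy_x=u(t)$ as a model of a fluid driven by a pressure. He discovered that a drift of size $\Vert u\Vert_{H^{-5/4}}^2$ prevents local controllability in small time. Nguyen and Tran \cite{NT} extended the obstruction to every time. Perrin \cite{Perrin} identified the profiles responsible for this exponent, and built singular profiles which produce a continuum of other exponents. These works rest on explicit one-dimensional formulas, and do not say what happens to the fluid itself. We answer this question.

Let $\Sigma$ be the reflection $x_1\mapsto-x_1$. When $\Sigma\Omega=\Omega$, we call a vector field \emph{symmetric} if $\Sigma v(\Sigma x)=v(x)$, and \emph{antisymmetric} if $\Sigma v(\Sigma x)=-v(x)$. In Marbach's model, the interval is symmetric about its midpoint and the force is antisymmetric. We consider three classical devices with the same structure. In each of them we assume $\Sigma\Omega=\Omega$.
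\begin{itemize}
\item[(P)] \emph{Porous medium.} $\Omega=\T^d\setminus\mathcal K$, where $\mathcal K$ is a nonempty smooth compact subset of $(-\frac12,\frac12)^d$, and $f=e_1$. Up to its sign, the control is the imposed pressure gradient.
\item[(C)] \emph{Corrugated channel.} $\Omega=\{x\in\T\times\R:\ h_-(x_1)<x_2<h_+(x_1)\}$, where $h_-$ and $h_+$ are not both constant, and $f=e_1$.
\item[(R)] \emph{Rotating container.} $\Omega\subset\R^2$ is simply connected and is not a disc, and $f=x^\perp=(-x_2,x_1)$. Then $-u$ is the angular acceleration of the container and $y$ is the velocity relative to it. The Coriolis and centrifugal forces are gradients, and are included in $\nabla p$.
\end{itemize}

\begin{theorem}[The three devices: accessible version]\label{thm:A}
The systems \textup{(P)}, \textup{(C)} and \textup{(R)} are not small-time locally null-controllable. More precisely, there is a smooth field $\varphi$ such that, for every $M>0$, if $T>0$ and $\eta>0$ are small enough, no control with $\Vert u\Vert_{L^1(0,T)}\le M$ steers $\eta\varphi$ to rest. The obstruction is a drift quantified by the $H^{-3/2}$ norm of the control. For a generic shape in each of the three classes, local null controllability with small controls fails in every time $T>0$.
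\end{theorem}

This drift is well known in fluid mechanics. A flow which oscillates along a wall with velocity $U\cos(\omega t)$ generates a steady secondary motion, called \emph{steady streaming}. According to Rayleigh's law, this motion is driven by the slip velocity $-\frac{3}{4\omega}UU'$, which is unchanged when the sign of the forcing is reversed. Theorem \ref{thm:A} says that no choice of waveform can reverse the streaming while bringing the fluid to rest.

The same mechanism works for general forces. Let $\mu$ be the Leray projection of $f$, which we call the \emph{source profile} and assume to be nonzero. Its trace $U:=\mu|_\Gamma$ is tangent to $\Gamma$. We define the \emph{streaming field}
\begin{equation}\label{eq:S}
\cS:=-\frac12\big(\nabla_UU+2(\dv_\Gamma U)\,U\big),
\end{equation}
where $\nabla_UU$ is the tangential part of $\mu\cdot\nabla\mu$ on $\Gamma$. If $d=2$, then $\cS=-\frac34\nabla_\Gamma|U|^2$, and $\cS/(2\omega)$ is Rayleigh's slip velocity.

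\begin{theorem}[General profiles: accessible version]\label{thm:B}
Assume that $\Sigma\Omega=\Omega$, that $\mu$ is antisymmetric, and that $\cS\not\equiv0$. Then \eqref{eq:NS} is not small-time locally null-controllable, and the obstruction is quantified by one of the norms $H^{-1}$, $H^{-5/4}$, $H^{-3/2}$ of the control. If the inverses of the distinct Stokes eigenvalues excited by $\mu$ have an infinite sum, the obstruction holds in every time.
\end{theorem}

The assumption on $\cS$ is mild. In dimension two, it means that $|\mu|$ is not constant along some wall. In a three-dimensional container with positive Gauss curvature, it means that $\mu$ does not vanish identically on the wall.

\subsection{Definitions and well-posedness}

\subsubsection{Functional spaces}

We write $\rho=\operatorname{dist}(\cdot,\Gamma)$ and fix a collar $\{\rho<\rho_0\}$ on whose closure $\rho$ is smooth. There, $\nu=\nabla\rho$ extends the \emph{inner} normal. We write $\Vert\cdot\Vert$ for the $L^2(\Omega)$ norm, and $\langle\cdot,\cdot\rangle$ for the scalar product, extended bilinearly to complex fields.

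Let $H$ be the space of divergence-free $L^2$ fields which are tangent to $\Gamma$. Let $P$ be the orthogonal projection onto $H$, whose kernel consists of the gradients. The Stokes operator is $A=-P\Delta$, with $D(A)=H\cap H^1_0\cap H^2$. It is positive, self-adjoint, and has compact resolvent. We use the following standard facts \cite{Temam,GaldiBook}: $\Vert v\Vert_{H^2}\le C\Vert Av\Vert$ on $D(A)$, the eigenfunctions of $A$ are smooth, and $P$ preserves $C^\infty(\overline\Omega)$. We set $X^\beta=D(A^{\beta/2})$ and $X^{-\beta}=(X^\beta)'$ for $\beta\ge0$. Thus $X^1=H\cap H^1_0$.

Scalar functions on $[0,T]$ are extended by zero to $\R$. With $\jo=(1+\omega^2)^{1/2}$, we set
\[
\widehat v(\omega)=\int_\R v(t)e^{-i\omega t}\dd t,\qquad |v|_\beta^2=\frac1{2\pi}\int_\R\jo^{2\beta}|\widehat v(\omega)|^2\dd\omega .
\]
Up to a constant, $|\cdot|_\beta$ is the $\widetilde H^\beta(0,T)$ norm of \cite{Perrin}. The primitive of the control is denoted by
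\[
a(t):=\int_0^tu(\tau)\dd\tau,\qquad t\in[0,T].
\]
For $\beta<\frac12$, one has
\begin{equation}\label{eq:primitive}
|a|_\beta\le C_T|u|_{\beta-1},\qquad |u|_{\beta-1}\le C\big(|a|_\beta+|a(T)|\big),
\end{equation}
where $C_T$ is bounded for $T<1$. The first inequality is \cite[Lemma B.6]{Perrin}. The second holds because $u-a'$ is $a(T)$ times the Dirac mass at $T$.

\subsubsection{Well-posedness}

For $y_0\in H$, a \emph{Leray solution} is a weak solution $y\in L^2(0,T;X^1)$ of \eqref{eq:NS}, weakly continuous with values in $H$, such that
\[
\frac12\Vert y(t)\Vert^2+\int_0^t\Vert\nabla y\Vert^2\le\frac12\Vert y_0\Vert^2+\int_0^tu\,\langle\mu,y\rangle,\qquad t\in[0,T].
\]
Such solutions exist, and they are unique if $d=2$ \cite{Temam}. Our results hold for all of them.

\subsubsection{Power series expansion}

Let $y_1\in H^1(0,T;H)\cap L^2(0,T;D(A))$ be the solution of
\[
\partial_ty_1+Ay_1=u\mu,\qquad y_1(0)=0.
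\]
A \emph{lost direction} is an eigenfunction $\varphi$, with $A\varphi=\lambda\varphi$ and $\Vert\varphi\Vert=1$, such that $\langle\mu,\varphi\rangle=0$. Let $D\varphi$ be the symmetric part of $\nabla\varphi$, and set
\[
q(v,w):=\int_\Omega v\cdot(D\varphi)w\dd x .
\]
If $v,w\in H^1$ are divergence-free, then $2q(v,w)=-\langle v\cdot\nabla w+w\cdot\nabla v,\varphi\rangle$. Testing \eqref{eq:NS} against $e^{\lambda t}\varphi$ therefore gives
\begin{equation}\label{eq:identity}
e^{\lambda T}\langle y(T),\varphi\rangle-\langle y_0,\varphi\rangle=\int_0^Te^{\lambda t}q(y,y)\dd t .
\end{equation}
The quadratic term of the expansion is obtained by replacing $y$ with $y_1$ on the right-hand side.

\subsection{Detailed results}

\subsubsection{Controllability and drifts}

\begin{definition}
Let $\sigma\in(-1,0]$. The system \eqref{eq:NS} is \emph{locally null-controllable at time $T$} if, for every $M>0$ and every sufficiently small $y_0\in H$, there are a control with $|u|_\sigma\le M$ and a Leray solution with $y(T)=0$. It is \emph{STLC} if this holds for all $T>0$, and \emph{FTLC} if it holds for some $T>0$.
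\end{definition}

\begin{definition}\label{def:drift}
Let $\varphi$ be a lost direction, $\alpha\ne0$ and $r\in[-\frac32,-1]$. Set $\cN:=|e^{\lambda t/2}a|_{r+1}$, and consider the estimate
\begin{equation}\label{eq:drift}
\Big|e^{\lambda T}\langle y(T),\varphi\rangle-\langle y_0,\varphi\rangle-\alpha\,\cN^2\Big|\le\varepsilon\,\cN^2+C\big(\Vert y_0\Vert^2+\Vert y(T)\Vert_{X^{-1}}^2\big),
\end{equation}
required for all Leray solutions with $\Vert y_0\Vert\le1$ and $|u|_\sigma\le M$. There is an \emph{$H^r$-drift along $\varphi$, with coefficient $\alpha$},
\begin{enumerate}[label=(\roman*)]
\item \emph{in small time}, if for all $\sigma\in(-1,0]$ and $\varepsilon,M>0$ there are $T_0,C>0$ such that \eqref{eq:drift} holds for all $T\le T_0$;
\item \emph{in every time}, if for all $\sigma\in(-1,0]$ and $\varepsilon,T>0$ there are $M,C>0$ such that \eqref{eq:drift} holds.
\end{enumerate}
\end{definition}

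The first property rules out STLC and the second rules out FTLC; see Corollary \ref{cor:obstruction}. The range $\sigma>-1$ is the whole subcritical range, since $\Vert a\Vert_{L^2}$ is invariant under the Navier--Stokes scaling. For comparison, the results of \cite{NT,Perrin} on the constant profile assume smallness for $\sigma=-\frac34$.

\subsubsection{Quadratic kernel}

Let $G=\nabla\pi$, where $\Delta\pi=0$ in $\Omega$ and $\partial_\nu\pi=\dv_\Gamma U$ on $\Gamma$. This is the potential flow displaced by the boundary layer. We define three continuous linear forms on $D(A)$:
\begin{equation}\label{eq:alpha}
\begin{gathered}
\alpha_0(\varphi)=-\langle\mu\cdot\nabla\mu,\varphi\rangle,\qquad
\alpha_1(\varphi)=-\frac1{\sqrt2}\langle\mu\cdot\nabla G+G\cdot\nabla\mu,\varphi\rangle,\\
\alpha_2(\varphi)=\int_\Gamma\cS\cdot\partial_\nu\varphi .
\end{gathered}
\end{equation}
The form $\alpha_0$ is zero exactly when $\mu$ is a steady Euler flow. Propositions \ref{prop:frequency} and \ref{prop:kernel} show that the quadratic term acts on $a$ essentially as a Fourier multiplier $K$, and that
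\begin{equation}\label{eq:K}
K(\omega)=\alpha_0(\varphi)+\frac{\alpha_1(\varphi)}{\jo^{1/2}}+\frac{\alpha_2(\varphi)}{\jo}+\mathcal O\big(\jo^{-5/4}\big).
\end{equation}

\subsubsection{Obstructions to STLC}

\begin{theorem}[Obstructions to STLC]\label{thm:STLC}\leavevmode
\begin{enumerate}[label=(\roman*)]
\item Let $\varphi$ be a lost direction for which the numbers $\alpha_j(\varphi)$ are not all zero, and let $j$ be the smallest index with $\alpha_j(\varphi)\ne0$. If $j\ge1$, assume that $\mu$ is a steady Euler flow. Then there is an $H^{-1-j/4}$-drift along $\varphi$ in small time, with coefficient $\alpha_j(\varphi)$.
\item Assume that $\Sigma\Omega=\Omega$, that $\mu$ is antisymmetric and that $\cS\not\equiv0$. Then the form $\alpha_2$ is nonzero. If $j$ is the smallest index for which the form $\alpha_j$ is nonzero, then some symmetric eigenfunction satisfies the assumptions of (i) with this $j$.
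\end{enumerate}
\end{theorem}

Part (i) needs no symmetry. For the Burgers equation with constant profile, the interaction of the boundary layer with itself produces the exponent $-\frac54$. Here incompressibility gives $U\cdot(D\varphi)U=0$ on $\Gamma$, so that this interaction is weaker and produces $-\frac32$. The exponent $-\frac54$ now comes from the interaction of $G$ with the vorticity of $\mu$. Remark \ref{rem:54} gives an example.

\subsubsection{Obstructions to FTLC}

Let $\operatorname{Sp}_\mu$ be the set of eigenvalues of $A$, counted without multiplicity, whose eigenspace is not orthogonal to $\mu$.

\begin{theorem}[Obstructions to FTLC]\label{thm:FTLC}
Under the assumptions of Theorem \ref{thm:STLC} (i) or (ii), suppose that
\begin{equation}\label{eq:Muntz}
\sum_{\Lambda\in\operatorname{Sp}_\mu}\frac1\Lambda=+\infty .
\end{equation}
Then the same drift holds in every time.
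\end{theorem}

In \cite{NT,Perrin}, finite-time obstructions require the kernel to have a constant sign. On a general domain there is no formula with which to check this. Under \eqref{eq:Muntz}, we show instead that every control which nearly returns $y_1$ to zero must oscillate rapidly. Only the tail of $K$ then matters.

\subsubsection{The three devices}

Let $\Omega$ belong to one of the classes (P), (C), (R). Let $\Theta$ be the set of $\Sigma$-invariant functions $\theta\in C^\infty(\Gamma)$ in a small open $C^1$-ball centred at zero, with the $C^\infty$ topology. This is a Baire space. If the ball is small enough, the surface $\Gamma_\theta=\{x+\theta(x)\nu(x):x\in\Gamma\}$ bounds a domain $\Omega_\theta$ of the same class.

\begin{theorem}[Streaming obstruction]\label{thm:devices}
In the cases \textup{(P)}, \textup{(C)} and \textup{(R)}, there is an $H^{-3/2}$-drift in small time along some symmetric eigenfunction $\varphi$, with coefficient $\int_\Gamma\cS\cdot\partial_\nu\varphi$. For $\theta$ in a residual subset of $\Theta$, the system posed in $\Omega_\theta$ has such a drift in every time.
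\end{theorem}

The excluded shapes have no drift: in a flat channel or a disc, the solution starting from rest is exactly $y_1$. Our results have three limitations. As in \cite{Marbach,NT,Perrin}, we need a lost direction, and we need a bound on the control. Moreover, we prove \eqref{eq:Muntz} for generic shapes only, and not for a prescribed shape such as an ellipse.

\subsection{Additional bibliographical comments}

\textbf{Quadratic obstructions.}
In finite dimension, quadratic drifts have integer orders \cite{BM18}. The case $j=0$ of Theorem \ref{thm:STLC} is the analogue of the classical obstruction caused by the bracket $[f_1,[f_1,f_0]]$. Besides the Burgers equation, fractional drifts are known for a parabolic model \cite{BM20} and for the Korteweg--de Vries equation \cite{CKN}; see \cite{Perrin} for further references. All the examples that we know are one-dimensional. The Fourier analysis of the quadratic term comes from \cite{BM20,CKN,NT}. The division of the proof into kernel asymptotics, remainder estimates and closed loop estimates follows \cite{Perrin}.

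\textbf{Controllability through the nonlinearity.}
The failure of the linear test does not settle our question, even when infinitely many directions are lost. Such directions are recovered at second order in \cite{BM20}, and by the return method in \cite{CL} for the Navier--Stokes equations with a distributed control having one component. On the torus, finitely many scalar controls give approximate controllability \cite{AS,Shirikyan}. For linear equations, it is classical that divergent M\"untz sums prevent null controllability by scalar controls \cite{AI}.

\textbf{Steady streaming.}
The slip law goes back to Rayleigh \cite{Rayleigh}. For its extension to curved walls in three dimensions, see \cite{Nyborg,RS} and the survey \cite{Riley}. We claim no novelty for the expression \eqref{eq:S}, which these works obtain by formal expansions for time-harmonic flows. Galdi \cite{Galdi} proved that the far field of a periodically translating body has a steady character.

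\textbf{Generic spectral properties.}
The Stokes spectrum is generically simple \cite{OZ,CKL}, and the eigenfunctions of the Dirichlet Laplacian generically have nonzero means \cite{Boulard}. Symmetric domains are exceptional for such statements, so we give a separate proof. It uses the method of repeated shape differentiation of \cite{Henry} and, as in \cite{CKL}, deformations which concentrate at a point.

\subsection{Organization of the paper}

Section \ref{sec:frequency} describes the boundary layer and expresses the quadratic term in frequency. Section \ref{sec:kernel} proves \eqref{eq:K} and gives criteria for $\cS\not\equiv0$. Section \ref{sec:obstructions} deduces the main results, using the remainder estimates of Section \ref{sec:remainders}. The genericity of \eqref{eq:Muntz} is proved in Appendix \ref{sec:generic}.

In Sections \ref{sec:frequency} to \ref{sec:remainders}, we fix $T_1>0$ and $s\in(0,\frac14)$, and we assume $T\le T_1$. The constants in $\lesssim$ and $\mathcal O$ may depend on $\Omega,\mu,\varphi,T_1,s$, but not on $T,u,y_0,\omega$. For fixed $c$ and $\beta$, multiplication by $e^{ct}$ is bounded for $|\cdot|_\beta$ on functions supported in $[0,T_1]$. We use this without further mention.

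\section{Expression of the quadratic expansion in frequency}\label{sec:frequency}

Set $z=y_1-a\mu$ on $[0,T]$. Extend $z$ by zero for $t<0$, and by $z(t)=e^{-(t-T)A}z(T)$ for $t>T$. Then $z\in C(\R;H)$ and $\partial_tz+A(z+a\mu)=0$ on $\R$, with values in $X^{-2}$. Hence
\begin{equation}\label{eq:YZ}
\widehat z=\widehat a\,Z,\qquad Z(\omega):=-A(A+i\omega)^{-1}\mu,\qquad Y(\omega):=\mu+Z(\omega)=i\omega(A+i\omega)^{-1}\mu .
\end{equation}
The \emph{quadratic kernel} is the real, even, continuous function
\[
K(\omega):=q\big(Y(\omega),\overline{Y(\omega)}\big).
\]

\subsection{The Stokes layer}

Set $\kappa=(1+i\omega)^{1/2}$ and $E=e^{-\kappa\rho}$. Then $|\kappa|=\jo^{1/2}$ and $\re\kappa\ge|\kappa|/\sqrt2$, so that
\begin{equation}\label{eq:E}
\Vert\rho^\beta E\Vert\lesssim|\kappa|^{-\frac12-\beta}\quad\text{for each fixed }\beta\ge0 .
\end{equation}

\begin{lemma}\label{lem:layer}
There are smooth real fields $V,W$ supported in the collar, with $V\cdot\nu=0$ in the collar and $V=U$, $W=G$ on $\Gamma$, such that for all $\omega\in\R$,
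\begin{equation}\label{eq:layer}
Z=-EV+\kappa^{-1}(G-EW)+\cR,\qquad|\kappa|^2\Vert\cR\Vert+|\kappa|\,\Vert\cR\Vert_{H^1}+\Vert\cR\Vert_{H^2}\lesssim1 .
\end{equation}
In particular, $\Vert Z(\omega)\Vert\lesssim\jo^{-1/4}$.
\end{lemma}

\begin{proof}
Set $\Vert w\Vert_\omega=|\kappa|^2\Vert w\Vert+\Vert w\Vert_{H^2}$. By interpolation, this norm controls $|\kappa|\Vert w\Vert_{H^1}$. We write $w\equiv\widetilde w$ when $\Vert w-\widetilde w\Vert_\omega\lesssim1$. The spectral theorem and elliptic regularity give
\begin{equation}\label{eq:resolvent}
\Vert(A+i\omega)^{-1}Pw\Vert_\omega\lesssim\Vert w\Vert .
\end{equation}
For a fixed smooth real field $v\in H$, set $\mathcal Dv=v-(A+i\omega)^{-1}(i\omega v-P\Delta v)$. This field is divergence-free, equals $v$ on $\Gamma$, and satisfies $P(i\omega-\Delta)\mathcal Dv=0$. By \eqref{eq:resolvent}, one has $\Vert\mathcal Dv\Vert_\omega\lesssim|\kappa|^2$ and $Z\equiv-\mathcal D\mu$.

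\textbf{Step 1: a divergence-free layer.}
Let $\chi_0$ be a smooth cutoff supported in $[0,\rho_0)$ and equal to $1$ near $0$. For $x'\in\Gamma$, set
\[
V_v(x'+\varrho\,\nu(x'))=\chi_0(\varrho)\Big(1-\frac\varrho2\Delta\rho(x')\Big)v(x').
\]
Then $V_v\cdot\nu=0$ and $2\partial_\nu V_v+(\Delta\rho)V_v=\mathcal O(\rho)$. Consider the antisymmetric tensor $B_{ik}=\nu_i(V_v)_k-(V_v)_i\nu_k$, and set $(W_v)_i=\sum_k\partial_kB_{ik}$. The fields $W_v$ and
\[
L_v:=E\,(V_v+\kappa^{-1}W_v)=\Big(\kappa^{-1}\sum_k\partial_k(EB_{ik})\Big)_i
\]
are divergence-free. Moreover $W_v\cdot\nu=\dv V_v=\dv_\Gamma v$ on $\Gamma$. For any smooth field $w$ supported in the collar,
\[
(i\omega-\Delta)(Ew)=E\big[\kappa\,(2\partial_\nu w+(\Delta\rho)w)-w-\Delta w\big].
\]
Thus $|(i\omega-\Delta)L_v|\lesssim(1+|\kappa|\rho)|E|$, which is bounded in $L^2$ by \eqref{eq:E}.

\textbf{Step 2: correction of the trace.}
The field $G_v=W_v-PW_v$ is the gradient of a harmonic function, and $G_v\cdot\nu=\dv_\Gamma v$. In particular, $G_\mu=G$. The field $L_v-\kappa^{-1}G_v-\kappa^{-1}\mathcal D(PW_v)$ is divergence-free and equals $v$ on $\Gamma$. Its image by $P(i\omega-\Delta)$ is that of $L_v$. Hence \eqref{eq:resolvent} gives
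\begin{equation}\label{eq:recursion}
\mathcal Dv\equiv E\,(V_v+\kappa^{-1}W_v)-\kappa^{-1}G_v-\kappa^{-1}\mathcal D(PW_v).
\end{equation}
The fields $EW_v$, $G_v$ and $\mathcal D(PW_v)$ are $\mathcal O(|\kappa|^2)$ for $\Vert\cdot\Vert_\omega$. Therefore \eqref{eq:recursion} implies $\kappa^{-1}\mathcal Dv\equiv\kappa^{-1}EV_v$. We apply this to $v_1=PW_\mu$, and insert the result in \eqref{eq:recursion} with $v=\mu$. This gives \eqref{eq:layer}, with $V=V_\mu$ and $W=W_\mu-V_{v_1}$.
\end{proof}

\subsection{Reduction to the kernel}

\begin{proposition}\label{prop:frequency}
One has
\begin{equation}\label{eq:aT}
|a(T)|\lesssim|a|_{-5/8}+\Vert y_1(T)\Vert_{X^{-1}},
\end{equation}
and, with $\widetilde a=e^{\lambda t/2}a$,
\[
\left|\int_0^Te^{\lambda t}q(y_1,y_1)\dd t-\frac1{2\pi}\int_\R K(\omega)\big|\widehat{\widetilde a}(\omega)\big|^2\dd\omega\right|\lesssim|a|_{-5/8}^2+\Vert y_1(T)\Vert_{X^{-1}}^2 .
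\]
\end{proposition}

\begin{proof}
\textbf{Step 1: the final time.}
If $A\psi=\Lambda\psi$, an integration by parts in Duhamel's formula gives
\begin{equation}\label{eq:moment}
\langle y_1(T),\psi\rangle=\langle\mu,\psi\rangle\Big(a(T)-\Lambda\int_0^Te^{-\Lambda(T-t)}a(t)\dd t\Big).
\end{equation}
Fix one $\psi$ with $\langle\mu,\psi\rangle\ne0$. After multiplication by a fixed cutoff, the exponential is bounded in $H^{5/8}(\R)$. This proves \eqref{eq:aT}.

Let $\chi\in C_c^\infty(\R;\R)$ be equal to $e^{\lambda t/2}$ on $[0,T_1]$, and let $\mathcal Y$ be the Fourier multiplier with symbol $Y$. By \eqref{eq:YZ}, $\mathcal Ya=a\mu+z$ equals $0$ for $t<0$, $y_1$ on $(0,T)$, and $z$ for $t>T$. Moreover,
\[
\int_T^\infty\Vert z\Vert^2\dd t=\frac12\Vert z(T)\Vert_{X^{-1}}^2\lesssim\Vert y_1(T)\Vert_{X^{-1}}^2+|a(T)|^2 .
\]
We may therefore replace $\int_0^Te^{\lambda t}q(y_1,y_1)$ with $\int_\R q(\chi\mathcal Ya,\chi\mathcal Ya)$.

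\textbf{Step 2: the weight.}
Write $\chi\mathcal Ya=\mathcal Y\widetilde a+w$. Then
\[
\widehat w(\omega)=\frac1{2\pi}\int_\R\widehat\chi(\omega-\xi)\big(Y(\xi)-Y(\omega)\big)\widehat a(\xi)\dd\xi .
\]
Since $Y'=-i(A+i\omega)^{-1}Z$, Lemma \ref{lem:layer} gives $\Vert Y'(\omega)\Vert\lesssim\jo^{-5/4}$. By Peetre's inequality,
\[
\jo^{5/8}\Vert Y(\xi)-Y(\omega)\Vert\lesssim\langle\omega-\xi\rangle^3\langle\xi\rangle^{-5/8}.
\]
Young's inequality then yields $\Vert w\Vert_{H^{5/8}(\R;H)}\lesssim|a|_{-5/8}$. As $Y$ is bounded, we also have $\Vert\mathcal Y\widetilde a\Vert_{H^{-5/8}(\R;H)}\lesssim|a|_{-5/8}$. Hence the terms containing $w$ are $\mathcal O(|a|_{-5/8}^2)$. Plancherel's formula, applied to $\int_\R q(\mathcal Y\widetilde a,\mathcal Y\widetilde a)$, concludes the proof.
\end{proof}

\section{Asymptotic properties of the kernel}\label{sec:kernel}

\subsection{The three coefficients}

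\begin{proposition}\label{prop:kernel}
The expansion \eqref{eq:K} holds for all $\omega\in\R$.
\end{proposition}

\begin{proof}
Since $K$ is even and continuous, we may assume $\omega\ge1$. Set
\begin{equation}\label{eq:g}
g:=P\big((D\varphi)\mu\big)=(D\varphi)\mu-\nabla p_0 .
\end{equation}
As $Z$ takes values in the complexification of $H$,
\[
K=q(\mu,\mu)+2\re\langle Z,g\rangle+q(Z,\overline Z),\qquad q(\mu,\mu)=\alpha_0(\varphi).
\]
On $\Gamma$, the vector $\partial_\nu\varphi$ is tangent, because $\varphi=0$ there and $\dv\varphi=0$. Also
\begin{equation}\label{eq:Dphi}
2\,v\cdot(D\varphi)w=(v\cdot\nu)(w\cdot\partial_\nu\varphi)+(w\cdot\nu)(v\cdot\partial_\nu\varphi)\quad\text{on }\Gamma .
\end{equation}
Finally, $(2\re\kappa)^2=2\jo+2$ and $\re\frac{\kappa}{i\omega}=\frac1{2\re\kappa}$.

\textbf{Step 1: the term linear in $Z$.}
We have $i\omega Z=P\Delta Y$, and $Y=0$ on $\Gamma$. Green's formula gives
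\[
i\omega\langle Z,g\rangle=\langle Y,\Delta g\rangle-\int_\Gamma\partial_\nu Y\cdot g .
\]
By the trace inequality, $\Vert\partial_\nu\cR\Vert_{L^2(\Gamma)}^2\lesssim\Vert\cR\Vert_{H^1}\Vert\cR\Vert_{H^2}\lesssim|\kappa|^{-1}$. Thus \eqref{eq:layer} gives
\[
\partial_\nu Y=\kappa U+(\partial_\nu\mu-\partial_\nu V+W)+\mathcal O(|\kappa|^{-1/2})\quad\text{in }L^2(\Gamma).
\]
Since $\Vert Y-\mu\Vert\lesssim|\kappa|^{-1/2}$, we obtain
\[
i\omega\langle Z,g\rangle=-\kappa\int_\Gamma U\cdot g+c+\mathcal O(|\kappa|^{-1/2})
\]
for some \emph{real} constant $c$. This constant does not contribute to $\re\langle Z,g\rangle$, so that
\[
2\re\langle Z,g\rangle=-\frac{\sqrt2}{\jo^{1/2}}\int_\Gamma U\cdot g+\mathcal O(\jo^{-5/4}).
\]
By \eqref{eq:Dphi}, $U\cdot(D\varphi)U=0$ on $\Gamma$. Using also $\langle G,g\rangle=0$, we find
\[
\int_\Gamma U\cdot g=\int_\Gamma p_0\dv_\Gamma U=\int_\Gamma p_0\,G\cdot\nu=-\langle G,\nabla p_0\rangle=-q(\mu,G).
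\]
Since $\sqrt2\,q(\mu,G)=\alpha_1(\varphi)$, this is the second term of \eqref{eq:K}.

\textbf{Step 2: the term quadratic in $Z$.}
We insert \eqref{eq:layer} in $q(Z,\overline Z)$. The terms containing $\cR$ are $\mathcal O(|\kappa|^{-5/2})$. Since $G\cdot\nabla G$ is a gradient, $q(G,G)=0$, and so $|\kappa|^{-2}q(G-EW,G-\overline EW)=\mathcal O(|\kappa|^{-3})$. For the two remaining terms, we use
\[
\int_\Omega\rho^ke^{-\gamma\rho}\psi\dd x=\gamma^{-1-k}\int_\Gamma\psi+\mathcal O(|\kappa|^{-2-k}),\qquad k\in\{0,1\},\quad\gamma\in\{\kappa,2\re\kappa\},
\]
which holds for $\psi$ smooth and supported in the collar.

First, $V\cdot\nabla|E|^2=0$, and $\varphi/\rho$ is smooth in the collar with trace $\partial_\nu\varphi$. Hence
\begin{align*}
q(EV,\overline EV)&=-\int_\Omega|E|^2\,\varphi\cdot\big(V\cdot\nabla V+(\dv V)V\big)\dd x\\
&=-\frac1{2\jo}\int_\Gamma\big(\nabla_UU+(\dv_\Gamma U)U\big)\cdot\partial_\nu\varphi+\mathcal O(|\kappa|^{-3}).
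\end{align*}
Second, by \eqref{eq:Dphi}, both $2V\cdot(D\varphi)G$ and $2V\cdot(D\varphi)W$ equal $(\dv_\Gamma U)\,U\cdot\partial_\nu\varphi$ on $\Gamma$. Moreover,
\[
\re\Big[\frac1{\overline\kappa}\Big(\frac1\kappa-\frac1{2\re\kappa}\Big)\Big]=\frac1{2|\kappa|^2}=\frac1{2\jo}.
\]
Therefore
\[
-2\re q\big(EV,\overline\kappa^{\,-1}(G-\overline EW)\big)=-\frac1{2\jo}\int_\Gamma(\dv_\Gamma U)\,U\cdot\partial_\nu\varphi+\mathcal O(|\kappa|^{-3}).
\]
Summing, we get $q(Z,\overline Z)=\alpha_2(\varphi)\jo^{-1}+\mathcal O(\jo^{-5/4})$.
\end{proof}

\subsection{Non-vanishing of the streaming field}

We use Serrin's theorem \cite{Serrin} in the following form. Let $\psi>0$ solve $-\Delta\psi=c_0+c_1\psi$, with constants $c_0,c_1$, in a smooth bounded planar domain. If $\psi=0$ and $\partial_\nu\psi$ is constant on the boundary, then the domain is a disc.

\begin{proposition}\label{prop:S}
One has $\cS\not\equiv0$ in each of the following cases:
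\begin{enumerate}[label=(\roman*)]
\item $d=2$, and $|U|$ is not constant on some component of $\Gamma$;
\item $d=3$, and $U\not\equiv0$ on some component of $\Gamma$ with positive Gauss curvature;
\item \textup{(P)}, \textup{(C)} or \textup{(R)}. In these three cases, the forms $\alpha_0$ and $\alpha_1$ are zero.
\end{enumerate}
\end{proposition}

\begin{proof}
Case (i) follows from $\cS=-\frac34\nabla_\Gamma|U|^2$. In the other cases, we assume $\cS\equiv0$ and seek a contradiction. Where $U\ne0$, write $U=|U|e$. The components of \eqref{eq:S} orthogonal and parallel to $e$ give
\begin{equation}\label{eq:Szero}
\nabla_ee=0,\qquad\dv_\Gamma\big(|U|^{1/2}U\big)=0 .
\end{equation}
The second identity holds on all of $\Gamma$, since $|U|^{1/2}U$ is $C^1$ and has zero derivative where $U=0$.

\underline{Case (ii).} By \eqref{eq:Szero}, the integral curves of $e$ are geodesics, and $J=|U|^{-3/2}$ satisfies $J'/J=\dv_\Gamma e$ along them. The Riccati equation for $\dv_\Gamma e$ then gives $J''+kJ=0$, where $k>0$ is the Gauss curvature. This is impossible at a point of the component where $|U|$ is maximal.

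\underline{Cases (P) and (C).} Here $\mu=e_1+\nabla\phi$ with $\phi$ periodic. The field $\mu$ is curl-free, its components are harmonic, and it is nonzero because it has circulation $1$ along some closed curve. Since $\mu$ and $G$ are curl-free, $\mu\cdot\nabla\mu$ and $\mu\cdot\nabla G+G\cdot\nabla\mu$ are gradients. So $\alpha_0=\alpha_1=0$.

In case (P), the function $x_1+\phi$ is single-valued on $\Gamma$, and $U$ is its tangential gradient. Testing the second identity of \eqref{eq:Szero} against it gives $\int_\Gamma|U|^{5/2}=0$. The maximum principle then yields $\mu=0$, a contradiction.

In case (C), $|\mu|^2$ is subharmonic and constant on each wall. It thus attains its maximum at every point of one wall. This wall is a periodic graph, so its curvature vanishes somewhere. At such a point, $\partial_\nu|\mu|^2=2\nu\cdot(\mu\cdot\nabla\mu)=0$. By Hopf's lemma, $|\mu|$ is constant, and so $2|\nabla\mu|^2=\Delta|\mu|^2=0$. A nonzero constant vector is then tangent to both walls, which must be flat. This is excluded.

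\underline{Case (R).} Here $\mu=-\nabla^\perp\psi$, where $-\Delta\psi=2$ in $\Omega$ and $\psi=0$ on $\Gamma$. As $|U|=\partial_\nu\psi$ is constant, Serrin's theorem shows that $\Omega$ is a disc, which is excluded. For planar divergence-free fields,
\begin{equation}\label{eq:curl}
\curl(v\cdot\nabla w+w\cdot\nabla v)=v\cdot\nabla\curl w+w\cdot\nabla\curl v .
\end{equation}
Since $\curl\mu=2$, $\curl G=0$ and $\Omega$ is simply connected, we get $\alpha_0=\alpha_1=0$.
\end{proof}

\begin{remark}\label{rem:54}
The exponent $-\frac54$ does occur. Take $\Omega$ as in \textup{(R)} and $\mu=\nabla^\perp\psi$, where $\psi>0$ is the first eigenfunction of the Dirichlet Laplacian. This is an antisymmetric steady Euler flow. By \eqref{eq:curl}, the curl of $\mu\cdot\nabla G+G\cdot\nabla\mu$ is a nonzero multiple of $G\cdot\nabla\psi$. On $\Gamma$, this is a nonzero multiple of the tangential derivative of $|U|^2$, which is not identically zero by Serrin's theorem. Hence $\alpha_0=0$ and $\alpha_1\ne0$.
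\end{remark}

\section{Quadratic obstructions}\label{sec:obstructions}

\subsection{Drift estimates in small time and in finite time}

\begin{proof}[Proof of Theorems \ref{thm:STLC} and \ref{thm:FTLC}]
\textbf{Step 1: the size of the control.}
Given $\sigma\in(-1,0]$, choose $s\in(0,\frac14)$ with $2s\le\sigma+1$. We take $T_1=\frac12$ in small time, and $T_1=T$ in finite time. The H\"older and Sobolev inequalities give $|a|_0\lesssim T^{2s}|a|_{2s}$. By interpolation and \eqref{eq:primitive},
\[
\delta:=|a|_s\lesssim T^s|a|_{2s}\lesssim T^sM .
\]
In both parts of Definition \ref{def:drift}, we can therefore make $\delta$ as small as we wish.

\textbf{Step 2: the drift.}
Let $\varphi$ and $j$ be as in Theorem \ref{thm:STLC} (i). The quantity $\cN=|e^{\lambda t/2}a|_{-j/4}$ is comparable to $|a|_{-j/4}$. Let $\mathcal I$ be the left-hand side of \eqref{eq:drift}, with $\alpha=\alpha_j(\varphi)$. By Proposition \ref{prop:kernel},
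\[
K(\omega)=\alpha_j(\varphi)\jo^{-j/2}+\mathcal O\big(\jo^{-j/2-1/4}\big).
\]
We apply Proposition \ref{prop:remainder}, with $N=|a|_0$ if $j=0$ and $N=|a|_{-1/2}$ if $j\ge1$. In both cases $N\lesssim\cN$. Together with \eqref{eq:identity} and Proposition \ref{prop:frequency}, this gives
\[
\mathcal I\lesssim|a|_{-j/4-1/8}^2+\Vert y_1(T)\Vert_{X^{-1}}^2+\delta\cN^2+\cN\Vert y_0\Vert+\Vert y_0\Vert^2
\]
and
\begin{equation}\label{eq:y1T}
\Vert y_1(T)\Vert_{X^{-1}}\lesssim\Vert y(T)\Vert_{X^{-1}}+\Vert y_0\Vert+\delta\cN .
\end{equation}
Let $\varepsilon'\in(0,1)$. If $T$ is small enough, or if \eqref{eq:Muntz} holds, Lemma \ref{lem:closed} bounds the first term. We obtain
\[
\mathcal I\le\big(C\varepsilon'+C\delta+C_{\varepsilon'}\delta^2\big)\cN^2+C_{\varepsilon'}\big(\Vert y_0\Vert^2+\Vert y(T)\Vert_{X^{-1}}^2\big),
\]
where $C$ does not depend on $\varepsilon'$. Choosing first $\varepsilon'$ and then $\delta$ small proves \eqref{eq:drift}.

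\textbf{Step 3: the symmetric case.}
We prove Theorem \ref{thm:STLC} (ii). Extend $\cS$ to a smooth field $\widetilde\cS$, supported in the collar and orthogonal to $\nu$. The field with components
\[
\sum_k\partial_k\Big(\frac{\rho^2}2\big(\widetilde\cS_i\nu_k-\nu_i\widetilde\cS_k\big)\Big)=\rho\,\widetilde\cS_i+\mathcal O(\rho^2)
\]
belongs to $D(A)$, and its image by $\alpha_2$ is $\int_\Gamma|\cS|^2>0$. So $\alpha_2\ne0$.

The reflection commutes with $A$. Hence there is a basis of eigenfunctions, total in $D(A)$, each of which is symmetric or antisymmetric. The fields $\mu$ and $G$ are antisymmetric, so $\mu\cdot\nabla\mu$, $\mu\cdot\nabla G+G\cdot\nabla\mu$ and $\cS$ are symmetric. The forms \eqref{eq:alpha} thus vanish on antisymmetric fields. The first nonzero form $\alpha_j$ is therefore nonzero on some symmetric eigenfunction, which is orthogonal to $\mu$. If $j\ge1$, then $\alpha_0=0$, so $\mu$ is a steady Euler flow.
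\end{proof}

\subsection{Obstruction to controllability}

Replacing $\varphi$ with $-\varphi$ if necessary, we may assume $\alpha_j(\varphi)>0$.

\begin{corollary}\label{cor:obstruction}
Let $\sigma\in(-1,0]$. Under the assumptions of Theorem \ref{thm:STLC}, for every $M>0$ there are $T_0,\eta_0,c>0$ with the following property. If $T\le T_0$, $|u|_\sigma\le M$ and $0<\eta\le\eta_0$, then every Leray solution with $y_0=\eta\varphi$ satisfies
\[
\Vert y(T)\Vert_{X^{-1}}+\Vert y(T)\Vert_{X^{-1}}^2\ge c\big(\eta+|u|_{-1-j/4}^2\big).
\]
If \eqref{eq:Muntz} holds, then for every $T>0$ the same estimate holds for some $M,\eta_0,c>0$.
\end{corollary}

\begin{proof}
With $\varepsilon=\alpha_j(\varphi)/2$, estimate \eqref{eq:drift} gives
\[
\eta+\tfrac12\alpha_j(\varphi)\,\cN^2\le e^{\lambda T}\lambda^{1/2}\Vert y(T)\Vert_{X^{-1}}+C\eta^2+C\Vert y(T)\Vert_{X^{-1}}^2 .
\]
For small $\eta$, we absorb $C\eta^2$. Finally, \eqref{eq:primitive}, \eqref{eq:aT} and \eqref{eq:y1T} give $|u|_{-1-j/4}\lesssim\cN+\Vert y(T)\Vert_{X^{-1}}+\eta$.
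\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:devices}, \ref{thm:A} and \ref{thm:B}]
In the cases (P), (C) and (R), the fields $f$ and $\mu$ are antisymmetric. By Proposition \ref{prop:S}, Theorem \ref{thm:STLC} (ii) applies with $j=2$. By Proposition \ref{prop:generic}, Theorem \ref{thm:FTLC} applies for generic $\theta$. This proves Theorem \ref{thm:devices}. The two accessible statements then follow from Corollary \ref{cor:obstruction}, since $|u|_\sigma\lesssim\Vert u\Vert_{L^1}$ for $\sigma<-\frac12$.
\end{proof}

\section{Remainder estimates}\label{sec:remainders}

Throughout this section, $\delta=|a|_s$. When $\mu$ is an Euler flow, the energy estimate bounds $y-y_1$ in terms of $|a|_{-1/4}$. This is not enough, because the drift may be as weak as $|a|_{-1/2}^2$. We gain the missing quarter of a derivative in time by working in $X^{-1/2}$, where Hardy's inequality takes advantage of the thinness of the layer.

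\subsection{Estimates for the linearized system}

Interpolating between $H$ and $X^1$, with Hardy's and Sobolev's inequalities, gives
\begin{equation}\label{eq:Hardy}
\Vert\rho^{-1/2}v\Vert+\Vert v\Vert_{L^3}\lesssim\Vert v\Vert_{X^{1/2}} .
\end{equation}
By duality and the embedding $X^1\subset L^6$,
\begin{equation}\label{eq:dual}
\Vert Pw\Vert_{X^{-1/2}}\lesssim\Vert\rho^{1/2}w\Vert,\qquad\Vert P(v\cdot\nabla v)\Vert_{X^{-1/2}}\lesssim\Vert v\Vert_{X^1}^2 .
\end{equation}
On $(0,T)$, we define
\[
F:=y_1\cdot\nabla y_1-a^2\mu\cdot\nabla\mu=y_1\cdot\nabla z+a\,z\cdot\nabla\mu,\qquad\cL v:=P(y_1\cdot\nabla v+v\cdot\nabla y_1).
\]

\begin{lemma}\label{lem:linear}
There are nonnegative functions $m$, $n_0$, $n_{1/2}$ of time such that, for $\beta\in\{0,\frac12\}$,
\begin{equation}\label{eq:mn}
\Vert m\Vert_{L^{2/(1-s)}(\R)}\lesssim\delta,\qquad\Vert n_\beta\Vert_{L^2(\R)}\lesssim|a|_{-\frac14-\frac\beta2},
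\end{equation}
and such that, almost everywhere in $(0,T)$,
\[
\Vert y_1\Vert_{L^\infty}\lesssim m,\qquad\Vert\rho^\beta z\Vert\lesssim n_\beta,\qquad\Vert\rho^\beta F\Vert\lesssim m\,n_\beta,\qquad\Vert\cL v\Vert_{X^{-1/2}}\lesssim m\Vert v\Vert_{X^{1/2}} .
\]
\end{lemma}

\begin{proof}
\textbf{Step 1: definition of $m$ and $n_\beta$.}
Define $\ell(t,\rho)$, for $\rho>0$, by $\widehat\ell=e^{-\kappa\rho}\,\widehat a$. Then $z=-\ell V+z^\flat$, where $z^\flat$ has Fourier transform $\widehat a\,Z^\flat$, with $Z^\flat=Z+EV$. The field $Z^\flat$ vanishes on $\Gamma$. By \eqref{eq:E} and \eqref{eq:layer},
\begin{equation}\label{eq:flat}
\Vert Z^\flat\Vert\lesssim|\kappa|^{-1},\qquad\Vert\rho^\beta\nabla Z^\flat\Vert\lesssim|\kappa|^{-\frac12-\beta},\qquad\Vert Z^\flat\Vert_{H^2}\lesssim|\kappa|^{\frac12}.
\end{equation}
We set
\begin{align*}
m&=|a|+\Vert\ell\Vert_{H^{\frac12+s}(\R_+)}+\Vert\rho\,\partial_\rho\ell\Vert_{H^{\frac12+s}(\R_+)}+\Vert z^\flat\Vert_{H^{\frac32+s}(\Omega)},\\
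n_\beta&=\Vert\rho^\beta\ell\Vert_{L^2(\R_+)}+\Vert\rho^{1+\beta}\partial_\rho\ell\Vert_{L^2(\R_+)}+\Vert z^\flat\Vert+\Vert\rho^\beta\nabla z^\flat\Vert .
\end{align*}
The bound on $n_\beta$ follows from \eqref{eq:flat} and Plancherel's formula. By interpolation, the norms of $e^{-\kappa\rho}$ and $\kappa\rho e^{-\kappa\rho}$ in $H^{1/2+s}(\R_+)$, and that of $Z^\flat$ in $H^{3/2+s}(\Omega)$, are $\mathcal O(|\kappa|^s)=\mathcal O(\jo^{s/2})$. Each term of $m$ is thus the norm of a Hilbert-valued function which is $\mathcal O(\delta)$ in $H^{s/2}(\R)$. Sobolev's embedding in time gives the bound on $m$.

\textbf{Step 2: estimates of $y_1$, $z$ and $F$.}
By Sobolev's embeddings in space, $m$ controls the $L^\infty$ norms of $\ell$, $\rho\,\partial_\rho\ell$ and $z^\flat$, and the $L^3$ norm of $\nabla z^\flat$. The bounds on $y_1$ and $z$ follow. Next,
\[
F=y_1\cdot\nabla z^\flat-\ell\,y_1\cdot\nabla V+a\,z\cdot\nabla\mu-(y_1\cdot\nu)(\partial_\rho\ell)V .
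\]
The first three terms are bounded directly. In the last one, $y_1\cdot\nu=(a\mu+z^\flat)\cdot\nu$, because $V\cdot\nu=0$. This function vanishes on $\Gamma$. By the trace theorem, its normal derivative is $\mathcal O(m)$ in $L^2(\{\rho=\varrho\})$, uniformly in $\varrho<\rho_0$. Therefore $\Vert y_1\cdot\nu\Vert_{L^2(\{\rho=\varrho\})}\lesssim\varrho\,m$. After integration in $\varrho$, the weighted norm of the last term is at most a constant times $m\Vert\rho^{1+\beta}\partial_\rho\ell\Vert_{L^2(\R_+)}$.

\textbf{Step 3: estimate of $\cL$.}
Let $v\in X^1$. The divergence form of $\cL$ gives $\Vert\cL v\Vert_{X^{-1}}\lesssim m\Vert v\Vert$. On the other hand,
\[
\Vert v\cdot\nabla y_1\Vert\lesssim\big(|a|+\Vert\ell\Vert_{L^\infty}\big)\Vert v\Vert+\Vert\rho\,\partial_\rho\ell\Vert_{L^\infty}\Vert v/\rho\Vert+\Vert\nabla z^\flat\Vert_{L^3}\Vert v\Vert_{L^6},
\]
so that $\Vert\cL v\Vert\lesssim m\Vert v\Vert_{X^1}$. We conclude by interpolation.
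\end{proof}

\subsection{Nonlinear remainder estimates}

\begin{proposition}\label{prop:remainder}
Let $N=|a|_0$, or, if $\mu$ is a steady Euler flow, let $N=|a|_{-1/2}$. There is $\delta_0\in(0,1)$ such that, if $\delta\le\delta_0$ and $\Vert y_0\Vert\le1$, every Leray solution satisfies
\begin{gather}
\Vert y(T)-y_1(T)\Vert_{X^{-1}}\lesssim\Vert y_0\Vert+\delta N,\label{eq:rem1}\\
\left|\int_0^Te^{\lambda t}\big(q(y,y)-q(y_1,y_1)\big)\dd t\right|\lesssim\delta N^2+N\Vert y_0\Vert+\Vert y_0\Vert^2 .\label{eq:rem2}
\end{gather}
\end{proposition}

\begin{proof}
Set $R=y-y_1$. Norms in time are taken on $(0,T)$ unless stated otherwise. By \eqref{eq:mn}, $\Vert m\Vert_{L^2}\lesssim\delta$.

\textbf{Step 1: the energy estimate.}
The regularity of $y_1$ allows us to use it as a test function for $y$. Combining the resulting identity with the energy inequality for $y$ and the energy equality for $y_1$, we get
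\[
\frac12\Vert R(t)\Vert^2+\int_0^t\Vert\nabla R\Vert^2\le\frac12\Vert y_0\Vert^2-\int_0^t\langle a^2\mu\cdot\nabla\mu+F,R\rangle+\int_0^t\langle R\cdot\nabla R,y_1\rangle .
\]
Let $\cE=\sup_t\Vert R\Vert+\Vert R\Vert_{L^2(X^1)}$, which is finite. By Lemma \ref{lem:linear}, the last term is $\mathcal O(\delta\cE^2)$, and $\Vert F\Vert_{L^1(L^2)}\lesssim\delta|a|_{-1/4}$. For small $\delta$, it follows that
\begin{equation}\label{eq:energy}
\cE\lesssim\Vert y_0\Vert+\delta|a|_{-1/4}+|a|_0^2\,\Vert P(\mu\cdot\nabla\mu)\Vert .
\end{equation}
If $N=|a|_0$, this gives $\cE\lesssim\Vert y_0\Vert+\delta N$. Since $\Vert y_1\Vert_{L^2(H)}\lesssim N$ by \eqref{eq:YZ}, both estimates follow in this case.

From now on, $P(\mu\cdot\nabla\mu)=0$ and $N=|a|_{-1/2}$. Interpolation between $|a|_{-1/2}$ and $|a|_s$ gives, as in \cite[Lemma B.8]{Perrin},
\begin{equation}\label{eq:interp}
|a|_{-1/4}^2\le\delta N,\qquad|a|_{-1/4}^2\,|a|_{-1/2+s}\le\delta N^2 .
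\end{equation}

\textbf{Step 2: the estimate in $X^{-1/2}$.}
One has
\[
\partial_tR+AR=-\cF,\qquad\cF:=PF+\cL R+P(R\cdot\nabla R).
\]
By \eqref{eq:dual} and Lemma \ref{lem:linear},
\begin{equation}\label{eq:source}
\Vert\cF\Vert_{X^{-1/2}}\lesssim m\big(n_{1/2}+\Vert R\Vert_{X^{1/2}}\big)+\Vert R\Vert_{X^1}^2 .
\end{equation}
In particular $\cF\in L^1(X^{-1/2})$, and testing against eigenfunctions shows that $R$ is given by Duhamel's formula. Let $\cE'=\sup_t\Vert R\Vert_{X^{-1/2}}+\Vert R\Vert_{L^2(X^{1/2})}$, which is finite. Then
\[
\cE'\lesssim\Vert y_0\Vert+\Vert\cF\Vert_{L^1(X^{-1/2})}\lesssim\Vert y_0\Vert+\delta N+\delta\cE'+\cE^2 .
\]
Using \eqref{eq:energy} and \eqref{eq:interp}, we obtain, for small $\delta$,
\begin{equation}\label{eq:weak}
\cE'\lesssim\Vert y_0\Vert+\delta N .
\end{equation}
This proves \eqref{eq:rem1}. With $g$ as in \eqref{eq:g}, write
\[
q(y,y)-q(y_1,y_1)=2a\langle R,g\rangle+2q(z,R)+q(R,R).
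\]
By \eqref{eq:Hardy}, $|q(z,R)|\lesssim\Vert\rho^{1/2}z\Vert\,\Vert R\Vert_{X^{1/2}}$. The last two terms therefore contribute $\mathcal O(N\cE'+\cE'^2)$ to \eqref{eq:rem2}, which is admissible.

\textbf{Step 3: the term $a\langle R,g\rangle$.}
We argue by duality. For $t\in\R$, set $b=e^{\lambda t}a$ and $\zeta(t)=\int_t^\infty b(\tau)e^{-(\tau-t)A}g\dd\tau$. Duhamel's formula and Fubini's theorem give
\begin{equation}\label{eq:duality}
\int_0^Tb\,\langle R,g\rangle\dd t=\langle y_0,\zeta(0)\rangle-\int_0^T\langle\cF,\zeta\rangle\dd t .
\end{equation}
The functions $e^{-\Lambda|t|}$ are bounded in $H^{1/2}(\R)$ as $\Lambda$ ranges over the spectrum of $A$. Expanding $g$ in eigenfunctions, we deduce that $\Vert\zeta(0)\Vert\lesssim N$.

Lemma \ref{lem:layer} applies to any smooth field of $H$. Applied to $g$, it shows that the spectral projection of $g$ on $[\omega,+\infty)$ has norm $\mathcal O(\omega^{-1/4})$. Hence $g\in X^{1/2-s}$, and
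\[
\Vert(A-i\omega)^{-1}g\Vert_{X^{1/2}}\lesssim\jo^{-1+s/2}.
\]
Since $\widehat\zeta=\widehat b\,(A-i\omega)^{-1}g$, Sobolev's embeddings in time give
\begin{align*}
\Vert\zeta\Vert_{L^{2/s}(X^{1/2})}&\lesssim\Vert\zeta\Vert_{H^{(1-s)/2}(\R;X^{1/2})}\lesssim N,\\
\Vert\zeta\Vert_{L^\infty(X^{1/2})}&\lesssim\Vert\zeta\Vert_{H^{(1+s)/2}(\R;X^{1/2})}\lesssim|a|_{-1/2+s}.
\end{align*}
We now use \eqref{eq:source} and H\"older's inequality, with $\frac{1-s}2+\frac12+\frac s2=1$. By \eqref{eq:energy}, \eqref{eq:interp} and \eqref{eq:weak},
\[
\int_0^T|\langle\cF,\zeta\rangle|\dd t\lesssim\delta(N+\cE')N+\cE^2|a|_{-1/2+s}\lesssim\delta N^2+N\Vert y_0\Vert+\Vert y_0\Vert^2 .
\]
Together with \eqref{eq:duality}, this proves \eqref{eq:rem2}.
\end{proof}

\subsection{Closed loop estimates}

This is the only place where \eqref{eq:Muntz} is used.

\begin{lemma}\label{lem:closed}
Let $\beta\in[0,\frac12]$ and $\varepsilon>0$.
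\begin{enumerate}[label=(\roman*)]
\item If $T$ is small enough, then $|a|_{-\beta-1/8}\le\varepsilon|a|_{-\beta}$ for all $u\in L^2(0,T)$.
\item If \eqref{eq:Muntz} holds, then for every $T>0$ there is $C>0$ such that, for all $u\in L^2(0,T)$,
\[
|a|_{-\beta-1/8}\le\varepsilon|a|_{-\beta}+C\Vert y_1(T)\Vert_{X^{-1}} .
\]
\end{enumerate}
\end{lemma}

\begin{proof}
If either statement fails, there is a sequence with $|a_k|_{-\beta}=1$ and $|a_k|_{-\beta-1/8}\ge\varepsilon$. In case (i), the final times tend to zero. In case (ii), the corresponding states $y_1(T)$ tend to zero in $X^{-1}$. The supports lie in a fixed compact set. After extraction, $a_k$ thus converges weakly in $H^{-\beta}(\R)$, and strongly in $H^{-\beta-1/8}(\R)$, to some $a_\infty\ne0$.

In case (i), $a_\infty$ is supported at the origin. No such nonzero distribution belongs to $H^{-1/2}(\R)$, a contradiction.

In case (ii), by \eqref{eq:aT}, we may assume that $a_k(T)$ converges to some $c\in\R$. Consider the entire function
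\[
\Psi(\Lambda)=c-\Lambda\big\langle a_\infty,e^{-\Lambda(T-\cdot)}\big\rangle .
\]
By \eqref{eq:moment}, it vanishes on $\operatorname{Sp}_\mu$. Since $a_\infty$ is supported in $[0,T]$, the Paley--Wiener--Schwartz theorem shows that $(1+\Lambda)^{-p}\Psi(\Lambda)$ is bounded on $\{\re\Lambda>0\}$ for some integer $p$. By \eqref{eq:Muntz}, its zeros violate the Blaschke condition. Hence $\Psi\equiv0$. Taking $\Lambda=0$ gives $c=0$, and then $a_\infty=0$, a contradiction.
\end{proof}

\appendix

\section{Genericity of the M\"untz condition}\label{sec:generic}

\begin{proposition}\label{prop:generic}
In the cases \textup{(P)}, \textup{(C)} and \textup{(R)}, condition \eqref{eq:Muntz} holds in $\Omega_\theta$ for all $\theta$ in a residual subset of $\Theta$.
\end{proposition}

\begin{proof}
In this proof, we restrict $A$ to antisymmetric fields. Let $\lambda_1(\theta)\le\lambda_2(\theta)\le\cdots$ be its eigenvalues in $\Omega_\theta$. Place $k$ disjoint balls of radius comparable to $k^{-1/d}$ on one side of the mirror. Put a rescaled copy of a fixed divergence-free test field in each ball, and antisymmetrize. The min--max principle gives $\lambda_k(\theta)\le C_\theta k^{2/d}\le C_\theta k$.

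Let $\Theta_k$ be the interior of the set of $\theta$ for which $\lambda_k(\theta)$ has multiplicity at most two and belongs to $\operatorname{Sp}_\mu$. Then \eqref{eq:Muntz} holds on $\bigcap_k\Theta_k$. It suffices to show that $\Theta_k$ meets any nonempty open set $\cU\subset\Theta$.

\textbf{Step 1: shape derivatives.}
We use the standard perturbation framework; see \cite{Henry,OZ,CKL}. One has $\Omega_\theta=\Phi_\theta(\Omega)$, for diffeomorphisms $\Phi_\theta$ which are affine in $\theta$ and commute with $\Sigma$. The Piola transform carries $\int|\nabla v|^2$, $\int|v|^2$ and $\int f\cdot v$ to forms on a fixed space, which depend smoothly on $\theta$. The eigenvalues are therefore continuous.

Shrink $\cU$ around a point where the multiplicity of $\lambda:=\lambda_k(\theta)$ is minimal. This multiplicity is then a constant $m$ on $\cU$. We may assume that $\lambda$, an orthonormal basis $\varphi_1,\dots,\varphi_m$ of its eigenspace $\cV$, and the inverse of $A-\lambda$ on $\cV^\perp$ depend smoothly on $\theta$. In the case where $f\perp\cV$ throughout $\cU$, we also introduce the antisymmetric field $w\ne0$ defined by
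\[
Aw=\lambda w+Pf,\qquad w\perp\cV .
\]
Below, $v$ denotes one of the $\varphi_i$, or $w$ when it is defined. By elliptic regularity, the pullback of $v$ depends smoothly on $\theta$ in every $C^l(\overline\Omega)$.

A variation of $\theta$ moves $\Gamma_\theta$ with a normal velocity $\vartheta$, which can be any smooth $\Sigma$-invariant function. The corresponding derivatives $\lambda'$ and $v'$, the latter taken at fixed $x$, are linear in $\vartheta$ and satisfy
\begin{equation}\label{eq:shape}
-\Delta v'+\nabla p'=\lambda v'+\lambda'v,\quad\dv v'=0\quad\text{in }\Omega_\theta,\qquad v'=-\vartheta\,\partial_\nu v\quad\text{on }\Gamma_\theta .
\end{equation}
Testing against $\varphi_i$ gives Hadamard's formula
\[
\lambda'\langle v,\varphi_i\rangle=\int_{\Gamma_\theta}\vartheta\,\partial_\nu v\cdot\partial_\nu\varphi_i .
\]
The functions $\partial_\nu v\cdot\partial_\nu\varphi_i$ are $\Sigma$-invariant. Hence, on $\Gamma_\theta$ and for all $\theta\in\cU$,
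\begin{equation}\label{eq:orth}
\partial_\nu\varphi_i\cdot\partial_\nu\varphi_l=|\partial_\nu\varphi_1|^2\,\delta_{il},\qquad\text{and}\qquad\partial_\nu w\cdot\partial_\nu\varphi_i=0\ \text{ if $w$ is defined}.
\end{equation}

\textbf{Step 2: the wall shear cannot vanish persistently.}
We claim that there are no nonempty open set $\cU'\subset\cU$ and open ball $B$ such that, for all $\theta\in\cU'$, the set $\Gamma_\theta\cap B$ is nonempty and $\partial_\nu v=0$ on it.

Suppose otherwise. We show by induction that all derivatives of $v$ vanish on $\Gamma_\theta\cap B$. Assume this up to order $l\ge1$, for all $\theta\in\cU'$. Let $\vartheta$ be supported in $B\cup\Sigma B$. If $\lambda'=0$, then $v'\in\cV$ by \eqref{eq:shape}. Thus $m+1$ linear conditions on $\vartheta$ ensure that $v'=0$. Differentiating the identity $\nabla^lv=0$ on the moving boundary then gives $\vartheta\,\partial_\nu\nabla^lv=0$. A nonzero $\vartheta$ satisfying these conditions can be found with support in any nonempty invariant open subset of $\Gamma_\theta\cap(B\cup\Sigma B)$. By continuity, $\partial_\nu\nabla^lv=0$ on $\Gamma_\theta\cap B$. The tangential derivatives of $\nabla^lv$ vanish too, which completes the induction.

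Since $\curl f$ is constant, so is $(\Delta+\lambda)\curl v$. This constant is zero, because $v$ is flat on $\Gamma_\theta\cap B$. The extension of $\curl v$ by zero across $\Gamma_\theta\cap B$ thus solves the Helmholtz equation, and is analytic. Hence $\curl v=0$ in $\Omega_\theta$. As $v\in X^1$, we get $v=0$, a contradiction.

Apply the claim to $\varphi_1$. After shrinking $\cU$, we find a ball $B$ such that, for all $\theta\in\cU$, the set $\Gamma_\theta\cap B$ is nonempty and $\partial_\nu\varphi_1$ does not vanish anywhere on it. The vectors $\partial_\nu\varphi_i$ are tangent to $\Gamma_\theta$, so \eqref{eq:orth} gives $m\le d-1\le2$.

If $f\not\perp\cV$ at some point of $\cU$, then this point belongs to $\Theta_k$, and we are done. Otherwise $w$ is defined. We will show that $\partial_\nu w=0$ on $\Gamma_\theta\cap B$ for all $\theta\in\cU$, which contradicts the claim. If $m=d-1$, this is immediate from \eqref{eq:orth}.

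\textbf{Step 3: the case $d=3$, $m=1$.}
By \eqref{eq:orth}, $\nabla\varphi_1:\nabla w=0$ on $\Gamma_\theta$ for all $\theta\in\cU$. Differentiating, we get
\begin{equation}\label{eq:second}
\partial_\nu\varphi_1'\cdot\partial_\nu w+\partial_\nu\varphi_1\cdot\partial_\nu w'=-\vartheta\,\partial_\nu(\nabla\varphi_1:\nabla w)\quad\text{on }\Gamma_\theta .
\end{equation}
The normalizations give $\langle\varphi_1',\varphi_1\rangle=0$ and $\langle w',\varphi_1\rangle=-\langle w,\varphi_1'\rangle$. Hadamard's formula gives $|\lambda'|\le C\Vert\vartheta\Vert_{L^1}$. Lifting the tangential boundary data in \eqref{eq:shape} by divergence-free fields, and inverting $A-\lambda$ on $\cV^\perp$, we obtain
\[
\Vert\varphi_1'\Vert_{H^1}+\Vert w'\Vert_{H^1}\le C\Vert\vartheta\Vert_{H^{1/2}(\Gamma_\theta)} .
\]

Fix $x_0\in\Gamma_\theta\cap B$ with $\Sigma x_0\ne x_0$. Such points are dense, since $\Gamma_\theta$ meets the mirror orthogonally. Let $\vartheta_0\in C_c^\infty(\R^3)$ satisfy $\vartheta_0(0)=1$. We take for $\vartheta$ the sum of $\vartheta_0((x-x_0)/\varepsilon)$ and of its mirror image, so that $\Vert\vartheta\Vert_{H^{1/2}(\Gamma_\theta)}\le C\varepsilon^{1/2}$.

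For $v\in\{\varphi_1,w\}$, the rescaled fields $v'(x_0+\varepsilon\,\cdot)$ are then bounded in $L^6$, and their gradients are bounded in $L^2$. By \eqref{eq:shape} and local boundary regularity for the Stokes system, they converge as $\varepsilon\to0$, locally smoothly up to the flattened boundary. The limit is the unique finite-energy solution of the homogeneous Stokes system in a half-space with boundary value $-\vartheta_0\,\partial_\nu v(x_0)$; see \cite[Chapter IV]{GaldiBook}.

For tangential data $h$, the tangential Fourier transform of this solution is
\[
\Big(\widehat h-\rho\,\frac{(\xi\cdot\widehat h)\,\xi}{|\xi|}-i\rho\,(\xi\cdot\widehat h)\,\nu\Big)e^{-|\xi|\rho}.
\]
The tangential part of its normal derivative at $\rho=0$ is $-|\xi|\widehat h-|\xi|^{-1}(\xi\cdot\widehat h)\xi$. Set $b_1=\partial_\nu\varphi_1(x_0)$ and $b_2=\partial_\nu w(x_0)$. We multiply \eqref{eq:second} by $\varepsilon$, let $\varepsilon\to0$, and take the Fourier transform on the tangent plane. This gives
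\[
\widehat{\vartheta_0}(\xi)\big(|\xi|^2\,b_1\cdot b_2+(\xi\cdot b_1)(\xi\cdot b_2)\big)=0
\]
for all tangent vectors $\xi$. Since $b_1\cdot b_2=0$ and $b_1\ne0$, it follows that $b_2=0$. This is the desired contradiction.
\end{proof}

\end{document}
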